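\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{assu}[prop]{Assumption}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathcal{S}'}

\title[Observability in polygons]{Observability of Schr\"odinger equations in rectilinear and regular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Jaffard, the Schr\"odinger equation in a rectangle is observable from every non empty open set. We prove that no other rectilinear polygon has this property, whatever the lengths of its sides, and that no regular polygon with five or more sides has it. In each of these billiards we construct solutions which remain in a band of periodic trajectories for arbitrarily long times. The proof combines a uniqueness theorem for one-sided spectra, applied along the singular geodesics, with a Diophantine choice of the frequencies.

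\medskip\noindent{\sc R\'esum\'e.}
D'apr\`es un th\'eor\`eme de Jaffard, l'\'equation de Schr\"odinger dans un rectangle est observable depuis tout ouvert non vide. Nous montrons qu'aucun autre polygone \`a angles droits, et aucun polygone r\'egulier ayant au moins cinq c\^ot\'es, ne poss\`ede cette propri\'et\'e.
\end{abstract}

\maketitle

\section{Notations and main results}

Let $\Omega\subset\R^2$ be a polygon, that is, a bounded connected open set whose boundary consists of finitely many disjoint simple closed polygonal lines. Let $\Delta$ be the Dirichlet Laplacian in $\Omega$, and consider the equation
\begin{equation}\label{schro}
(i\partial_t+\Delta)u=0,\qquad u|_{t=0}=u_0\in L^2(\Omega).
\end{equation}
An open set $\omega\subset\Omega$ is said to \emph{observe} \eqref{schro} if it has one of the following properties, which are classically equivalent (see \cite{BuZw04,Mi05}).
\begin{enumerate}
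\item There exist $T,C>0$ such that, for all $u_0\in L^2(\Omega)$,
$$\|u_0\|_{L^2(\Omega)}^2\le C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\omega)}\,dt.$$
\item For some $T>0$, the equation is exactly controllable by source terms in $L^2((0,T)\times\omega)$.
\item There exists $C>0$ such that, for all $E\in\R$ and $u\in D(\Delta)$,
$$\|u\|_{L^2(\Omega)}\le C\bigl(\|(\Delta+E)u\|_{L^2(\Omega)}+\|u\|_{L^2(\omega)}\bigr).$$
\end{enumerate}

In contrast with the wave equation, $\omega$ need not meet all the billiard trajectories. The basic example is the following.

\begin{theo}[Jaffard \cite{Ja90}, see also \cite{BuZw12}]\label{jaffard}
On a torus $\R^2/(A\Z\times B\Z)$, every non empty open set observes the Schr\"odinger equation, in every time $T>0$.
\end{theo}

By odd reflections, the same is true in the \emph{integrable} polygons: the rectangles, the equilateral triangle, the half equilateral triangle and the half square. Theorem~\ref{jaffard} has been extended to potentials and to higher dimensional tori (Burq--Zworski \cite{BuZw12}, Anantharaman--Maci\`a \cite{AnMa14}). Whether it extends to all polygons has remained open, and we know of no non integrable polygon for which the question is decided in the literature.

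The available results on such polygons are positive ones. Eigenfunctions cannot concentrate in the interior of a rectangular part (Burq--Zworski \cite{BuZw04}). Any neighbourhood of the set of vertices controls the eigenfunctions (Hassell--Hillairet--Marzuola \cite{HHM09}, Ceki\'c--Georgiev--Mukherjee \cite{CGM20}) and observes \eqref{schro} (Qu--Duan \cite{QuDu26}). In a rational polygon almost all eigenfunctions are equidistributed in position (Marklof--Rudnick \cite{MaRu12}).

Call a polygon \emph{rectilinear} if each of its sides is horizontal or vertical. Holes are allowed. Our main result decides the question in three families.

\begin{theo}\label{main}
Let $\Omega$ be a rectilinear polygon, a regular polygon, or a right triangle with an angle $\pi/N$, $N\geq3$ an integer. Then every non empty open set observes \eqref{schro} if and only if $\Omega$ is integrable.
\end{theo}

In view of Theorem~\ref{jaffard}, this follows from the next statement, which contradicts property (1) for every $T$.

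\begin{theo}\label{scars}
Assume that we are in one of the following cases.
\begin{itemize}
\item[(a)] $\Omega$ is a rectilinear polygon other than a rectangle, and $\omega=\Omega\setminus\overline R$, where $R\subset\Omega$ is the rectangle defined in Section~\ref{sec.rect}.
\item[(b)] $\Omega$ is a regular polygon with $N\ge5$ sides, and $\omega$ is a small disc around its centre.
\item[(c)] $\Omega$ is a right triangle with an angle $\pi/N$, where $N=5$ or $N\ge7$, and $\omega$ is a small neighbourhood in $\Omega$ of the corresponding vertex.
\end{itemize}
Then there exist $E_n\to+\infty$ and unit vectors $v_n\in L^2(\Omega)$, vanishing on $\omega$, such that
\begin{equation}\label{stationary}
\forall T>0,\qquad \lim_{n\to\infty}\ \sup_{|t|\le T}\|e^{it\Delta}v_n-e^{-itE_n}v_n\|_{L^2(\Omega)}=0.
\end{equation}
\end{theo}

\begin{coro}
For all $0<a<A$ and $0<b<B$, the Schr\"odinger equation in the L-shaped domain $\bigl((0,a)\times(0,B)\bigr)\cup\bigl((0,A)\times(0,b)\bigr)$ is not exactly controllable from the arm $(a,A)\times(0,b)$, in any time.
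\end{coro}

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[scale=1.1]
\fill[blue!35] (1,0) rectangle (2.4,0.9);
\draw[thick] (0,0)--(2.4,0)--(2.4,0.9)--(1,0.9)--(1,2.2)--(0,2.2)--cycle;
\draw[red,dashed,thick] (0,1.6)--(1,1.6);
\draw (0.5,0.8) node {$R$};
\draw (1.7,0.45) node {$\omega$};
\begin{scope}[shift={(5.5,1.1)}]
\fill[blue!35] (0,0) circle (0.4);
\draw[thick] (22.5:1.2)--(67.5:1.2)--(112.5:1.2)--(157.5:1.2)--(202.5:1.2)--(247.5:1.2)--(292.5:1.2)--(337.5:1.2)--cycle;
\draw (67.5:1.2)--(292.5:1.2);
\draw (112.5:1.2)--(247.5:1.2);
\draw[red,dashed,thick] (-1.108,0.25)--(1.108,0.25);
\draw (0,-0.05) node {$\omega$};
\end{scope}
\end{tikzpicture}
\end{center}
\caption{Two sets which do not observe \eqref{schro}. The dashed lines are the closed trajectories $\Gamma$ used in the proof.}
\end{figure}

\begin{rema}
By \eqref{stationary} and the spectral theorem, $v_n$ is asymptotic in $L^2$ to a quasi-mode with $\|(\Delta+E_n)\widetilde v_n\|_{L^2}=o(1)$. The usual truncated bouncing ball quasi-modes only give $O(1)$. They cannot rule out observability, since they also exist in a rectangle.
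\end{rema}

\begin{rema}
No arithmetic or genericity assumption is made on the side lengths in case (a). On the other hand, we do not claim that $v_n$ is close to a true eigenfunction. Our method requires a completely periodic direction, so it does not cover all rational polygons.
\end{rema}

The paper is organised as follows. In Section~\ref{sec.apriori} we work on a translation surface which is a union of vertical cylinders, and we bound the traces of quasi-modes on the boundaries of these cylinders. In Section~\ref{sec.quasi} we choose the frequency so that every nearly vertical propagating wave crosses its cylinder with a trivial phase. The variation of a quasi-mode across a cylinder then has a one-sided spectrum. Along a closed horizontal geodesic these variations add up to zero on an interval, hence everywhere, and this identity isolates a stationary state. In Section~\ref{sec.polygons} we return to polygons and prove Theorem~\ref{scars}. Three classical facts are recalled in an appendix.

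The functions $v_n$ are combinations of the \emph{superscars} of Bogomolny--Schmit \cite{BoSc04}. These authors predicted, on physical and numerical grounds, that diffraction by the corners acts as a Dirichlet condition on the boundary of a periodic band. Friedland--Uebersch\"ar \cite{FrUe22} constructed quasi-modes localised in momentum in rational polygons, with a width growing like a power of the energy. Separation of variables in a periodic band goes back, in this context, to \cite{BuZw04}. Our splitting into elliptic and hyperbolic regimes is the one in the non concentration estimate of Burq--G\'erard \cite[Section~3.1]{BuGe20}, and the rescaling in Section~\ref{sec.blow} is a second micro-localization along a geodesic, carried out here on the traces. The closing up of perpendicular trajectories used in Section~\ref{sec.polygons} is a classical observation, see Boshernitzan \cite{Bo92}.

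\section{A priori estimate on the saddle connections}\label{sec.apriori}

Let $X$ be a compact translation surface and $\Sigma$ a non empty finite subset containing the conical points. A \emph{saddle connection} is a geodesic segment with endpoints in $\Sigma$ and no point of $\Sigma$ in its interior. In this section and the next, $\Delta$ is the Friedrichs Laplacian on $X$, whose form domain is $H^1(X)$.

\begin{assu}\label{periodic}
The complement of the vertical saddle connections is a finite union of open cylinders $C=(0,w_C)_x\times(\R/L_C\Z)_y$.
\end{assu}

We call \emph{rims} of $C$ the two circles $x=0$ and $x=w_C$. Each vertical saddle connection belongs to two rims, one on each side of it. Put $\Lambda_C=(2\pi/L_C)\Z$. A sequence $\lambda_n\to+\infty$ is \emph{admissible} if, for each cylinder $C$,
\begin{itemize}
\item either $\lambda_n\in\Lambda_C$ for all $n$, in which case $C$ is called \emph{resonant},
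\item or $\inf_n\operatorname{dist}(\lambda_n,\Lambda_C)>0$.
\end{itemize}
There is then $c_0>0$ such that
\begin{equation}\label{gap}
\eta\in\Lambda_C,\quad |\eta|\ne\lambda_n\quad\Longrightarrow\quad\bigl||\eta|-\lambda_n\bigr|\ge c_0.
\end{equation}

\begin{prop}\label{apriori}
Let $(\lambda_n)$ be admissible and let $u_n\in D(\Delta)$ satisfy
\begin{equation}\label{quasi}
\|u_n\|_{L^2(X)}+\|(\Delta+\lambda_n^2)u_n\|_{L^2(X)}=O(1).
\end{equation}
Let $\varphi_b$ be the trace of $u_n$ on a rim $b$, seen as a periodic function of $y\in\R$. Then the sequence $\Phi_b=e^{-i\lambda_ny}\varphi_b$ is bounded in $\Sp(\R)$.
\end{prop}

In the proof we often omit the index $n$, which is assumed large. The constants implied by $\lesssim$ do not depend on $n$.

\subsection{Separation of variables}

\begin{lemm}\label{ode}
Fix $w>0$. Let $v\in H^2(0,w)$ solve $v''+\tau v=f$, and put $\rho=|\tau|^{1/2}$.
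\begin{enumerate}
\item If $\tau=0$ or $\tau\ge1$, then $|v(0)|+(1+\rho)^{-1}|v'(0)|\lesssim\|v\|_{L^2}+\|f\|_{L^2}$.
\item If $\tau\le-1$, then $|v'(0)+\rho v(0)|\lesssim\|v\|_{L^2}+\|f\|_{L^2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The case $\tau=0$ is the Sobolev inequality. In the hyperbolic regime $\tau\ge1$, Duhamel's formula gives
\begin{equation}\label{duhamel}
v(x)=v(0)\cos\rho x+\frac{v'(0)}{\rho}\sin\rho x+O\bigl(\rho^{-1}\|f\|_{L^2}\bigr),
\end{equation}
and the Gram matrix of $\cos\rho x$, $\sin\rho x$ in $L^2(0,w)$ is bounded from below uniformly for $\rho\geq1$. In the elliptic regime, take a smooth $\chi$ equal to $1$ near $0$ and to $0$ near $w$. Then
$$v'(0)+\rho v(0)=\int_0^w\bigl(v(\chi''-2\rho\chi')-f\chi\bigr)e^{-\rho x}\,dx,$$
and $\rho e^{-\rho x}$ is uniformly bounded on the support of $\chi'$.
\end{proof}

On a cylinder $C$ write $u=\sum_{\eta\in\Lambda_C}u_\eta(x)e^{i\eta y}$. With $f=(\Delta+\lambda^2)u$, we have
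$$u_\eta''+(\lambda^2-\eta^2)u_\eta=f_\eta.$$
If $b$ is a rim of $C$, put $L_b=L_C$, and let $\varphi_{b,\eta}$ and $\gamma_{b,\eta}$ be the value and the outward derivative of $u_\eta$ at the corresponding endpoint. Put $\rho_\eta=|\lambda^2-\eta^2|^{1/2}$. By \eqref{gap}, $\rho_\eta=0$ or $\rho_\eta\ge1$. Hence Lemma~\ref{ode} and \eqref{quasi} give
\begin{equation}\label{regimes}
\sum_{|\eta|\le\lambda}\Bigl(|\varphi_{b,\eta}|^2+\frac{|\gamma_{b,\eta}|^2}{(1+\rho_\eta)^2}\Bigr)+\sum_{|\eta|>\lambda}|\gamma_{b,\eta}-\rho_\eta\varphi_{b,\eta}|^2\lesssim1.
\end{equation}
It remains to estimate the evanescent coefficients $\varphi_{b,\eta}$, $|\eta|>\lambda$.

Let $v\in H^1(X)$, and let $v_{b,\eta}$ be the Fourier coefficients of its traces. In the identity $\int_X(\nabla u\cdot\nabla\bar v+\Delta u\,\bar v)=0$, integrate by parts mode by mode in each cylinder. This gives
\begin{equation}\label{green}
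\sum_bL_b\sum_\eta\gamma_{b,\eta}\overline{v_{b,\eta}}=0.
\end{equation}
The series converge absolutely, by \eqref{regimes} and because traces belong to $H^{1/2}$.

Suppose that two rims $b,b'$ share a saddle connection, and that their vertical coordinates are chosen to agree on it. Put $\gamma_b=\sum_\eta\gamma_{b,\eta}e^{i\eta y}$. Using $u\in H^1(X)$, and \eqref{green} with $v$ supported near an interior point of the saddle connection, we get
\begin{equation}\label{transmission}
\varphi_b=\varphi_{b'},\qquad\gamma_b+\gamma_{b'}=0\qquad\text{in the interior of the saddle connection.}
\end{equation}

Now take $v=u$ in \eqref{green}, and put $Q=\sum_bL_b\sum_{|\eta|>\lambda}\rho_\eta|\varphi_{b,\eta}|^2<\infty$. Since $\rho_\eta\le\lambda$ for $|\eta|\le\lambda$, estimate \eqref{regimes} yields $Q\lesssim\lambda+Q^{1/2}$, and therefore $Q\lesssim\lambda$. For $|\eta|>\lambda$ we have $\rho_\eta^2\ge\lambda(|\eta|-\lambda)$, so that by \eqref{gap}
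$$\sum_{\lambda<|\eta|\le\lambda+K}\rho_\eta^{-1}\lesssim(K/\lambda)^{1/2}.$$
The Cauchy--Schwarz inequality then gives the rough bound
\begin{equation}\label{rough}
\sum_{\lambda<|\eta|\le\lambda+K}|\varphi_{b,\eta}|\lesssim(\lambda K)^{1/4}\qquad\text{for all }K>0.
\end{equation}

\subsection{Second micro-localization}\label{sec.blow}

Fix $\beta\in C_0^\infty(\frac12,2)$ with $\sum_{K\in2^\Z}\beta(\xi/K)=1$ for $\xi>0$, and write $D=-i\partial$. Define
$$M=\max_b\ \sup_{K\in2^\Z}K^{-1/2}\|\beta(D/K)\Phi_b\|_{L^\infty(\R)}.$$
This number does not depend on the origins of the vertical coordinates. The term of index $K$ vanishes if $K\le c_0/2$, and it is $O((\lambda/K)^{1/4})$ by \eqref{rough}. In particular the supremum is attained.

\begin{lemm}\label{bounded}
The sequence $M=M_n$ is bounded.
\end{lemm}

\begin{proof}
Otherwise, along a subsequence, $M\to\infty$ and $M$ is attained on a fixed rim $b$, at a scale $K=K_n$ and at a point $y_n$. By the preceding remarks,
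$$K\ge c_0/2,\qquad K/\lambda\to0.$$
For a fixed small $\delta>0$, the point $y_n$ belongs to a closed interval of length $2\delta/K$ contained in a single saddle connection. Let $b'$ be the rim on the other side of it; we may assume that $b'$ is fixed. On both rims we take the centre of this interval as origin, so that $|Ky_n|\le\delta$. For $a\in\{b,b'\}$, with $\zeta_\eta=(\eta-\lambda)/K$, define
$$U_a(z)=\frac1{M\sqrt K}\sum_\eta\varphi_{a,\eta}e^{i\zeta_\eta z},\qquad
V_a(z)=\frac1{M\sqrt K}\sum_\eta\frac{\gamma_{a,\eta}}{\sqrt{2\lambda K}}e^{i\zeta_\eta z}.$$
By \eqref{transmission},
\begin{equation}\label{match}
U_b=U_{b'},\qquad V_b+V_{b'}=0\qquad\text{on }(-\delta,\delta).
\end{equation}
For $r\in2^\Z$ put $U_{a,r}=\beta(D/r)U_a$. By the definition of $M$,
\begin{equation}\label{normal}
\|U_{a,r}\|_{L^\infty}\le r^{1/2},\qquad|U_{b,1}(Ky_n)|=1.
\end{equation}

\emph{Step 1: reduction to positive frequencies.} Let $p_n(\zeta)=\bigl(\zeta+\frac K{2\lambda}\zeta^2\bigr)^{1/2}$ for $\zeta>0$. Then $\rho_\eta/\sqrt{2\lambda K}=p_n(\zeta_\eta)$ for $\eta>\lambda$. We claim that, in $\Sp(\R)$,
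\begin{equation}\label{split}
U_a=\sum_rU_{a,r}+O(M^{-1}),\qquad V_a=\sum_rp_n(D)U_{a,r}+O(M^{-1}).
\end{equation}
Pairing with a test function amounts to replacing $e^{i\zeta_\eta z}$ by $g(\zeta_\eta)$, with $g\in\mathcal S(\R)$. Since $K\ge c_0/2$,
$$\sum_\eta(1+|\zeta_\eta|)|g(\zeta_\eta)|^2\lesssim K.$$
For $|\eta|\le\lambda$ we have $(1+\rho_\eta)/\sqrt{2\lambda K}\lesssim1+|\zeta_\eta|^{1/2}$. By \eqref{regimes} and the Cauchy--Schwarz inequality, these frequencies contribute $O(M^{-1})$ to both sums. For the same reason, replacing $\gamma_{a,\eta}$ by $\rho_\eta\varphi_{a,\eta}$ for $|\eta|>\lambda$ costs $O(M^{-1})$. For $\eta<-\lambda$ we have $|\eta-\lambda|\geq2\lambda$ and $\rho_\eta/\sqrt{2\lambda K}\le|\zeta_\eta|$. By \eqref{rough} and the decay of $g$, the contribution of these frequencies is at most a constant times
$$\frac1{M\sqrt K}\sum_{H\in2^\Z,\ H\ge\lambda}(\lambda H)^{1/4}\frac KH\lesssim\frac1M\Bigl(\frac K\lambda\Bigr)^{1/2}.$$
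This proves \eqref{split}.

\emph{Step 2: passage to the limit.} By \eqref{normal}, Bernstein's inequality and a diagonal extraction, each $U_{a,r}$ converges locally uniformly to a bounded function $W_{a,r}$ with spectrum in $[r/2,2r]$. On a neighbourhood of this interval, $p_n$ tends to $\sqrt\zeta$ in $C^\infty$. Hence $p_n(D)U_{a,r}\to D^{1/2}W_{a,r}$ locally uniformly. Rescaling the multiplier shows moreover that $\|p_n(D)U_{a,r}\|_{L^\infty}\lesssim r+r^{3/2}$.

The series in \eqref{split} converge in $\Sp$ uniformly in $n$. Indeed the terms with $r\le1$ are summable in $L^\infty$, and the terms with $r\ge1$ are $O(r^{-\infty})$ against a test function. Consequently
$$U_a\to W_a=\sum_rW_{a,r},\qquad V_a\to Z_a=\sum_rD^{1/2}W_{a,r}\qquad\text{in }\Sp(\R).$$
These four distributions have their spectra in $[0,+\infty)$, and $\widehat Z_a=\sqrt\zeta\,\widehat W_a$ on $(0,+\infty)$.

\emph{Step 3: contradiction.} By \eqref{match} and Lemma~\ref{riesz}, we have $W_b=W_{b'}$ and $Z_b+Z_{b'}=0$ on the whole line. Thus $2\sqrt\zeta\,\widehat W_b=0$ on $(0,+\infty)$, and
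$$W_{b,1}=\lim_{n\to\infty}\beta(D)U_b=\beta(D)W_b=0.$$
But $(Ky_n)$ is bounded, so by \eqref{normal} the function $W_{b,1}$ has modulus $1$ at some point.
\end{proof}

We can now prove Proposition~\ref{apriori}. The estimates of Step~1, with $M$ and $K$ both replaced by $1$, show that the frequencies $\eta\le\lambda$ give a contribution to $\Phi_b$ which is bounded in $\Sp$. The remaining part is $\sum_K\beta(D/K)\Phi_b$. By Lemma~\ref{bounded} its terms are $O(K^{1/2})$ in $L^\infty$, so it is bounded in $\Sp$ as well. \qed

\section{Construction of quasi-modes}\label{sec.quasi}

\subsection{Chains of cylinders}

We keep Assumption~\ref{periodic}. A \emph{chain} is a finite cyclic sequence of cylinders $C_\nu$, possibly with repetitions, of widths $w_\nu$ and circumferences $L_\nu$, together with the following data:
\begin{itemize}
\item a vertical coordinate $y_\nu$ on $C_\nu$, that is, a choice of origin;
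\item a number $t_\nu\in\{0,L_\nu/2\}$.
\end{itemize}
We require that the point $(x,y_\nu)=(w_\nu,t_\nu)$ of the right rim of $C_\nu$ is not in $\Sigma$, and coincides in $X$ with the point $(0,0)$ of the left rim of $C_{\nu+1}$.

The main example is a closed horizontal geodesic $\Gamma$ avoiding $\Sigma$. The $C_\nu$ are the cylinders that it successively crosses, $y_\nu$ vanishes on the $\nu$-th arc of $\Gamma$, and $t_\nu=0$. The value $L_\nu/2$ will only be needed for the hexagon.

An admissible sequence $(\lambda_n)$ is \emph{tuned} to the chain if, for all $\nu$ and all $A>0$,
\begin{equation}\label{tuned}
\exp\Bigl(iw_\nu\sqrt{\lambda_n^2-\eta^2}+it_\nu\eta\Bigr)\longrightarrow1
\quad\text{uniformly for }\eta\in\Lambda_{C_\nu}\cap[\lambda_n-A,\lambda_n].
\end{equation}

\begin{prop}\label{chain}
Let $(\lambda_n)$ be tuned to a chain, and let $I$ be the set of indices $\nu$ for which $C_\nu$ is resonant. Assume that $k>0$ satisfies $kw_\nu\in2\pi\Z$ for all $\nu\in I$. Put $E_n=\lambda_n^2+k^2$ and
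\begin{equation}\label{psi}
\psi_{\lambda_n}=\sum_{\nu\in I}\frac1{L_\nu}\mathbf 1_{C_\nu}\sin(kx)\,e^{i\lambda_ny_\nu}.
\end{equation}
Then, for every $\epsilon>0$,
\begin{equation}\label{concentration}
\lim_{n\to\infty}\|\mathbf 1_{|\Delta+E_n|>\epsilon}\,\psi_{\lambda_n}\|_{L^2(X)}=0.
\end{equation}
\end{prop}

\begin{proof}
Let $u_n=(\Delta+E_n)^{-1}\mathbf 1_{|\Delta+E_n|>\epsilon}\psi_{\lambda_n}$. This sequence satisfies \eqref{quasi}. Denote by $u^\nu_\eta(x)$ its Fourier coefficients on $C_\nu$ in the coordinate $y_\nu$. Integrating by parts twice in $x$, and using $kw_\nu\in2\pi\Z$, we get
\begin{equation}\label{pairing}
\begin{aligned}
\|\mathbf 1_{|\Delta+E_n|>\epsilon}\psi_{\lambda_n}\|^2
&=\bigl((\Delta+E_n)u_n,\psi_{\lambda_n}\bigr)\\
&=\sum_{\nu\in I}\int_0^{w_\nu}\bigl((u^\nu_{\lambda_n})''+k^2u^\nu_{\lambda_n}\bigr)\sin(kx)\,dx\\
&=-k\sum_{\nu\in I}\bigl(u^\nu_{\lambda_n}(w_\nu)-u^\nu_{\lambda_n}(0)\bigr).
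\end{aligned}
\end{equation}
Let $\varphi_\nu^-$ and $\varphi_\nu^+$ be the traces of $u_n$ on the left and right rims of $C_\nu$, and consider on $\R$ the function
$$F_n(y)=e^{-i\lambda_ny}\sum_\nu\bigl(\varphi^+_\nu(y+t_\nu)-\varphi_\nu^-(y)\bigr)
=\sum_\nu\sum_{\eta\in\Lambda_{C_\nu}}a_{\nu,\eta}e^{i(\eta-\lambda_n)y},$$
where $a_{\nu,\eta}=e^{it_\nu\eta}u^\nu_\eta(w_\nu)-u^\nu_\eta(0)$. By Proposition~\ref{apriori}, $(F_n)$ is bounded in $\Sp$. By the definition of a chain, $\varphi_\nu^+(y+t_\nu)=\varphi_{\nu+1}^-(y)$ on a fixed interval around $0$. The sum is cyclic, so $F_n$ vanishes on this interval.

Next let $\lambda_n-A\le\eta<\lambda_n$. By \eqref{gap}, $\rho_\eta\to\infty$ uniformly. Since $e^{it_\nu\eta}=\pm1$, condition \eqref{tuned} gives
$$\sin(\rho_\eta w_\nu)\to0,\qquad e^{it_\nu\eta}\cos(\rho_\eta w_\nu)\to1.$$
By \eqref{duhamel} and \eqref{regimes}, $a_{\nu,\eta}\to0$ uniformly for these $\eta$, whose number is bounded. Therefore every limit point of $(F_n)$ in $\Sp$ has its spectrum in $[0,+\infty)$. It also vanishes on an interval, so it is zero by Lemma~\ref{riesz}. Hence $F_n\to0$ in $\Sp$.

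Finally, test $\widehat F_n$ against a function supported in $(-c_0,c_0)$ and equal to $1$ at the origin. By \eqref{gap} this gives $\sum_{\nu\in I}a_{\nu,\lambda_n}\to0$. For $\nu\in I$ and $n$ large, \eqref{tuned} with $\eta=\lambda_n$ shows that $e^{it_\nu\lambda_n}=1$. Thus the right hand side of \eqref{pairing} tends to $0$.
\end{proof}

\subsection{Choice of the frequencies}

The next result requires no relation between the widths and the circumferences of the cylinders.

\begin{prop}\label{diophantine}
Consider the chain of a closed horizontal geodesic avoiding $\Sigma$, and let $\lambda_0>0$. There is an admissible sequence $(\lambda_n)_{n\ge1}$, tuned to this chain, whose resonant cylinders are those with $\lambda_0\in\Lambda_C$. Moreover, the functions \eqref{psi} satisfy $\|\psi_{\lambda_n}\|_{L^2}\to\|\psi_{\lambda_0}\|_{L^2}$.
\end{prop}

\begin{proof}
Whenever $C_\nu=C_{\nu'}$, choose a real representative of the constant $y_\nu-y_{\nu'}$. Let $\mathcal L$ be the finite set formed by these numbers and by all the circumferences $L_C$, and let $d$ be its cardinality. By Dirichlet's theorem there are arbitrarily large integers $q$ such that
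$$q\lambda_0\ell\in\delta_\ell+2\pi\Z,\qquad|\delta_\ell|\le2\pi q^{-1/d}\qquad(\ell\in\mathcal L).$$
Fix $A,\epsilon>0$. We look for a frequency of the form
$$\lambda=\lambda_0(1+qs^2),\qquad s\in\{1,\dots,S\},$$
where $S$ will be chosen independently of $q$. For such $\lambda$, as $q\to\infty$,
\begin{equation}\label{phases}
e^{i\lambda\ell}=e^{i\lambda_0\ell}e^{is^2\delta_\ell}\longrightarrow e^{i\lambda_0\ell}\qquad(\ell\in\mathcal L).
\end{equation}

Let $C$ be a cylinder and $\theta=\delta_{L_C}/L_C$. Note that $\theta=0$ if $\lambda_0\in\Lambda_C$. For $\eta\in\Lambda_C$ we have
$$\lambda-\eta=\alpha+s^2\theta\qquad\text{with }\alpha\in\lambda_0+\Lambda_C.$$
For $q$ large, the condition $0<\lambda-\eta\le A$ forces $0<\alpha\le A+1$. This leaves a finite set of pairs $(C,\alpha)$, which depends on $A$ but not on $q$ or $S$. For each of them,
$$\sqrt{\lambda+\eta}=s\sqrt{2\lambda_0q}+O(q^{-1/2}),\qquad
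\sqrt{\lambda-\eta}=\sum_{j=0}^d\binom{1/2}j\alpha^{\frac12-j}\theta^js^{2j}+O(q^{-1}),$$
with constants depending on $A$ and $S$. Therefore
$$w_C\sqrt{\lambda^2-\eta^2}=P_{C,\alpha,q}(s)+O(q^{-1/2}),$$
where $P_{C,\alpha,q}$ is a real polynomial of degree at most $2d+1$ \emph{without constant term}.

The bound in Lemma~\ref{recurrence} does not depend on the coefficients of the polynomials. We can thus fix $S$ such that, for each $q$, some $s\le S$ puts all the numbers $P_{C,\alpha,q}(s)$ within $\epsilon$ of $2\pi\Z$. Taking $q$ large, we obtain an integer multiple $\lambda\ge1/\epsilon$ of $\lambda_0$ with the following two properties:
\begin{itemize}
\item the error in \eqref{phases} is at most $\epsilon$;
\item $w_C\sqrt{\lambda^2-\eta^2}$ is within $2\epsilon$ of $2\pi\Z$ for all $C$ and all $\eta\in\Lambda_C\cap[\lambda-A,\lambda]$.
\end{itemize}

Let $\lambda_n$ be the frequency obtained for $A=n$ and $\epsilon=1/n$. If $\lambda_0\in\Lambda_C$, then $\lambda_n\in\Lambda_C$. Otherwise $e^{i\lambda_nL_C}\to e^{i\lambda_0L_C}\ne1$. After discarding finitely many terms, the sequence is therefore admissible, and it is tuned. The norm of $\psi_{\lambda_n}$ is a continuous function of the numbers $e^{i\lambda_n\ell}$, $\ell\in\mathcal L$, which gives the last assertion.
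\end{proof}

\section{Back to polygons}\label{sec.polygons}

\subsection{Unfolding}

The polygons of Theorem~\ref{scars} are rational: the linear parts of the reflections in their sides generate a finite group $G$. We recall the unfolding construction \cite{ZeKa75}. Gluing the copies $g\overline\Omega$, $g\in G$, along corresponding sides gives a translation surface $X$. The group $G$ acts on $X$ by isometries, $g$ having derivative $g$, and the quotient map $\varpi:X\to\overline\Omega$ sends geodesics to billiard trajectories.

The orthogonal projector
$$\Pi u=\frac1{|G|}\sum_{g\in G}\det(g)\,u\circ g$$
commutes with $\Delta$. Restriction to $\Omega$ identifies $\Pi H^1(X)$ with $H^1_0(\Omega)$. It therefore identifies the Laplacian on the range of $\Pi$ with the Dirichlet Laplacian in $\Omega$. Let $\sigma$ be the reflection $(x,y)\mapsto(-x,y)$.

\begin{lemm}\label{fold}
Let $\psi_n=\psi_{\lambda_n}$ be as in Proposition~\ref{chain}, with $\liminf\|\psi_n\|>0$. Assume that either $\sigma\notin G$, or $\psi_n\circ\sigma=-\psi_n$. Then the conclusion of Theorem~\ref{scars} holds for every $\omega$ disjoint from $\bigcup_{\nu\in I}\varpi(C_\nu)$.
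\end{lemm}

\begin{proof}
If $g\notin\{\mathrm{Id},\sigma\}$, then $g$ does not fix the vector $(0,1)$. Hence $(\psi_n\circ g,\psi_n)\to0$, by the Riemann--Lebesgue lemma applied on finitely many fixed polygonal pieces of $X$. It follows that
$$\|\Pi\psi_n\|^2=(\Pi\psi_n,\psi_n)\ge|G|^{-1}\|\psi_n\|^2+o(1).$$
Let $v_n$ be the normalised restriction of $\Pi\psi_n$ to $\Omega$. It vanishes on $\omega$. It satisfies \eqref{concentration} for the Dirichlet Laplacian, and \eqref{stationary} follows from the spectral theorem.
\end{proof}

Suppose now that $\Omega$ has a vertical side $e$. Then $\sigma\in G$, and $\sigma$ fixes pointwise the copy of $e$ in $X$ which corresponds to $g=\mathrm{Id}$. By Poincar\'e recurrence, almost every horizontal geodesic issued from this segment returns to it without meeting $\Sigma$. Together with its image under $\sigma$, such an arc forms a closed horizontal geodesic $\Gamma$ with $\sigma\Gamma=\Gamma$. We call such a geodesic \emph{symmetric}.

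In that case $\sigma$ permutes the arcs of $\Gamma$, and in the coordinates of the corresponding cylinders it reads $(x,y)\mapsto(w_\nu-x,y)$. For $\nu\in I$ we have $\sin k(w_\nu-x)=-\sin kx$, so that $\psi_{\lambda_n}\circ\sigma=-\psi_{\lambda_n}$. Combining Propositions~\ref{chain} and~\ref{diophantine} with Lemma~\ref{fold}, we obtain the following criterion.

\begin{coro}\label{criterion}
Let $\Omega$ be a rational polygon whose unfolding satisfies Assumption~\ref{periodic}. Let $\Gamma$ be a symmetric closed horizontal geodesic avoiding $\Sigma$, and let $\lambda_0>0$. Suppose that the cylinders $C_\nu$ crossed by $\Gamma$ with $\lambda_0\in\Lambda_{C_\nu}$ all have the same width $w$, and that $\psi_{\lambda_0}\ne0$ for $k=2\pi/w$. Then the conclusion of Theorem~\ref{scars} holds for every $\omega$ disjoint from the projections of these cylinders.
\end{coro}

\subsection{Rectilinear polygons}\label{sec.rect}

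Let $\Sigma$ be the set of lifts of the vertices. Remove from $\Omega$ the maximal open vertical segments of $\Omega$ which end at a vertex. What remains is a finite union of open rectangles whose horizontal sides lie in $\partial\Omega$; we call them \emph{strips}. A strip of height $h$ lifts to two cylinders of circumference $2h$, exchanged by $\sigma$. So Assumption~\ref{periodic} holds.

Let $H$ be the largest height of a strip. Among the strips of height $H$, let $R$ be one whose right side has the smallest abscissa.

We claim that the right side of $R$ contains a segment of $\partial\Omega$. Otherwise the interior of this side lies in $\Omega$, and it is one of the removed segments. One of its endpoints is then a vertex, at which the vertical side of $\Omega$ points away from $R$. The strip adjacent to $R$ on the right is therefore taller than $R$, which is impossible.

Take a maximal horizontal segment of $\Omega$ which crosses $R$ and ends on this piece of $\partial\Omega$, at an ordinate which is not that of a vertex. The other strips that it crosses lie to the left of $R$, so their heights are smaller than $H$. This segment and its mirror image form a symmetric closed geodesic $\Gamma$.

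Choose $\lambda_0=\pi/H$. Then $\lambda_0\in\Lambda_C$ if and only if $C$ lies above a strip of height $H$. The only such cylinders on $\Gamma$ are the two lifts of $R$, and each is crossed once. Hence $\psi_{\lambda_0}\ne0$, and Corollary~\ref{criterion} applies with $\omega=\Omega\setminus\overline R$. This set is not empty unless $\Omega=R$. Case (a) is proved.

\subsection{Regular polygons and right triangles}\label{sec.regular}

Let $\Omega$ be the regular $N$-gon inscribed in the unit circle, and let $\Sigma$ be the set of lifts of its vertices. For an integer $1\le p\le N/2$, say that a billiard trajectory is of \emph{type} $p$ if it meets a side at the angle $p\pi/N$.

The segment which follows such a bounce joins the two legs of an isosceles trapezoid, parallel to its bases. These bases are chords spanning $p-1$ and $p+1$ sides; for $p=1$ the trapezoid is a triangle. The next bounce therefore occurs at the same angle, $p$ sides further on. At each step the relative position on the oriented side changes from $t\in(0,1)$ to $1-t$. Thus two consecutive segments have total length
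$$\ell_p=2\sin\frac{(p-1)\pi}N+2\sin\frac{(p+1)\pi}N=4\cos\frac\pi N\sin\frac{p\pi}N.$$
The trajectories of type $p$ are consequently periodic. On $X$ they fill cylinders of width $2\sin\frac\pi N\sin\frac{p\pi}N$, whose circumferences are integer multiples of $\ell_p$. If $p+1<N/2$, they avoid the open disc of radius $\cos\frac{(p+1)\pi}N$ around the centre.

Assume that $N=5$ or $N\ge7$, and place $\Omega$ so that one side is vertical. Every vertical geodesic of $X$ avoiding $\Sigma$ then has a type, and Assumption~\ref{periodic} holds. Let $\Gamma$ be a symmetric closed geodesic issued from the vertical side. It first crosses a cylinder of type $2$, then one of type $\min(4,N-4)$. Choose
$$p=1\ \text{ if }N=5,\qquad p=4\ \text{ if }N=12,\qquad p=2\ \text{ otherwise}.$$
In all cases $\Gamma$ crosses a cylinder of type $p$, we have $p+1<N/2$, and $\sin\frac{p\pi}N\notin\{\frac12,1\}$. By Lemma~\ref{sines}, $\ell_{p'}/\ell_p$ is irrational for every other type $p'$.

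Let $\lambda_*$ be a positive integer multiple of $2\pi/\ell_p$ such that $\lambda_*\in\Lambda_C$ for all cylinders $C$ of type $p$. For $\lambda_0=m\lambda_*$, with $m\ge1$ an integer, we then have $\lambda_0\in\Lambda_C$ exactly when $C$ is of type $p$. By Dirichlet's theorem we can choose $m$ so that the finitely many constants $e^{i\lambda_0(y_\nu-y_{\nu'})}$, for $C_\nu=C_{\nu'}$ of type $p$, all have positive real part. Then $\psi_{\lambda_0}\ne0$, and Corollary~\ref{criterion} proves case (b) for $N\ne6$.

The right triangle with an angle $\pi/N$ is a fundamental domain for the symmetry group of the $N$-gon. The centre and the midpoint of the side lift to regular points of its unfolding, and we take for $\Sigma$ the lifts of the third vertex. The unfolding of the $N$-gon is a finite translation cover of that of the triangle, unbranched outside $\Sigma$. It maps cylinders onto cylinders of the same width, and divides their circumferences by integers. These circumferences are thus rational multiples of the $\ell_p$, and the preceding argument applies without change. This proves case (c).

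\subsection{The hexagon}

Here all the circumferences are commensurable, and we use a chain with non zero shifts. Let $A_0,\dots,A_5$ be the consecutive vertices. The sides have length $1$, and we take two of them horizontal. Then $G$ has order $6$ and $\sigma\notin G$.

The vertical geodesics have type $1$ or $3$. The vertical saddle connections correspond to the twelve oriented short diagonals $A_j\to A_{j\pm2}$. There are five cylinders.
\begin{itemize}
\item Three \emph{wide} cylinders, of width $1$ and circumference $2\sqrt3$, lie above the three rectangles spanned by opposite sides. In the one above $A_0A_2A_3A_5$, the diagonal $A_3\to A_5$ faces $A_2\to A_0$, and $A_5\to A_3$ faces $A_0\to A_2$.
\item Two \emph{narrow} cylinders, of width $1/2$ and circumference $3\sqrt3$, correspond to the two senses of rotation. Their rims lie above the triangles $A_0A_2A_4$ and $A_1A_3A_5$, and $A_j$ has vertical coordinate $\pm j\sqrt3/2$, according to the sense. Crossing such a cylinder and then moving by half its circumference sends a point of a rim to its image under the central symmetry of the hexagon.
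\end{itemize}
Each saddle connection separates a wide cylinder from a narrow one. The midpoints of
$$A_0\to A_2,\qquad A_3\to A_5,\qquad A_2\to A_0,\qquad A_5\to A_3,$$
taken in this cyclic order or in the reverse one, are therefore the junction points of a chain. It passes once through each narrow cylinder, with $t_\nu=L_\nu/2$, and twice through a wide cylinder, with $t_\nu=0$.

Take $\lambda=2\pi m/(3\sqrt3)$ with $m\equiv2\bmod6$ and $m\to\infty$. Such a sequence is admissible, and only the narrow cylinders are resonant. Put $\tau_m=\pi\sqrt{2m}/(3\sqrt3)$. For $\eta=2\pi l/L_C$ with $0\le\lambda-\eta=O(1)$, we have
$$w_C\sqrt{\lambda^2-\eta^2}=\tau_m\sqrt j+o(1),\qquad
j=\begin{cases}m-l&\text{if $C$ is narrow},\\4m-6l&\text{if $C$ is wide}.\end{cases}$$
In both cases $e^{it_\nu\eta}=(-1)^j$, because $m$ is even. So \eqref{tuned} holds as soon as
\begin{equation}\label{kronecker}
\tau_m\sqrt j\longrightarrow\pi j\quad\text{in }\R/2\pi\Z,\qquad\text{for every integer }j\ge1.
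\end{equation}
Since $a\equiv a^2\bmod2$ for every integer $a$, it is enough to obtain \eqref{kronecker} for squarefree $j$. The square roots of the squarefree integers are linearly independent over $\mathbb Q$ \cite{Be40}. By Kronecker's theorem, any finite number of these conditions can be met, to any precision, by arbitrarily large real numbers $\tau$ in place of $\tau_m$. As $\tau_m\to\infty$ and $\tau_{m+6}-\tau_m\to0$, a diagonal argument gives a sequence of integers $m\equiv2\bmod6$ satisfying \eqref{kronecker}.

We apply Proposition~\ref{chain} with $k=4\pi$. Each resonant cylinder occurs once in the chain, so $\|\psi_\lambda\|$ is a positive constant. The narrow cylinders avoid the disc of radius $1/2$ around the centre. Lemma~\ref{fold} then gives case (b) for $N=6$, and the proof of Theorem~\ref{scars} is complete. \qed

\appendix

\section{Three classical facts}

\begin{lemm}\label{riesz}
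Let $W\in\Sp(\R)$ have its spectrum in $[0,+\infty)$. If $W$ vanishes on a non empty open interval, then $W=0$.
\end{lemm}

\begin{proof}
Let $\chi\in C_0^\infty(\R)$ be supported near $0$. The function $W*\chi$ has polynomial growth and vanishes on an interval. For $j$ large, $(z+i)^{-j}(W*\chi)(z)$ is in $L^2$ with spectrum in $[0,+\infty)$, so it belongs to the Hardy space of the upper half plane. By the uniqueness theorem of F. and M. Riesz it is zero. Now let $\chi$ tend to the Dirac mass.
\end{proof}

The next statement is the qualitative form of the theorem on simultaneous small fractional parts of polynomials. See Schmidt \cite{Sc77}, and Maynard \cite{Ma21} for a quantitative version.

\begin{lemm}\label{recurrence}
For all integers $J,d\ge1$ and all $\epsilon>0$, there exists $S=S(J,d,\epsilon)$ with the following property. If $P_1,\dots,P_J$ are real polynomials of degree at most $d$ with $P_j(0)=0$, then some integer $1\le s\le S$ satisfies $\operatorname{dist}(P_j(s),\Z)\le\epsilon$ for all $j$.
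\end{lemm}

\begin{lemm}\label{sines}
Let $0<a<b\le\pi/2$ be rational multiples of $\pi$. If $\sin a/\sin b$ is rational, then $a=\pi/6$ and $b=\pi/2$.
\end{lemm}

\begin{proof}
Up to a root of unity, $2\sin a$ equals $1-e^{2ia}$, so it is an algebraic integer. If $b=\pi/2$, it is rational and lies in $(0,2)$, hence it equals $1$.

Suppose $b<\pi/2$. Let $\ell$ be a prime, and extend the $\ell$-adic valuation of $\mathbb Q$ to the algebraic numbers. For a root of unity $\zeta\ne1$, the valuation of $1-\zeta$ is $1/(\ell^{j-1}(\ell-1))$ if $\zeta$ has order $\ell^j$, and is $0$ if its order is not a power of $\ell$. For $\zeta\ne\pm1$ it therefore lies in $[0,1)$. The valuation of the rational number $\sin a/\sin b$ is thus an integer in $(-1,1)$, for every $\ell$. This forces $\sin a=\sin b$, a contradiction.
\end{proof}

\end{document}
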